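\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath, amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[prop]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\bk}{\mathbf k}
\newcommand{\Nef}{\mathrm{Nef}}
\newcommand{\Div}{\mathrm{Div}}

\title[Counting rational curves on del Pezzo surfaces]
{Counting rational curves on del Pezzo surfaces\\ via rank two bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tanimoto used the homological sieve to count rational curves of a given class on split del Pezzo surfaces over $\mathbb F_q$ for large $q$. We give a short elementary proof of his asymptotic formulas which works for every $q$. It uses M\"obius inversion, the divisor bound, and the splitting of rank two bundles on $\PP^1$. For split surfaces of degree $5$ and $4$ it gives Manin's conjecture on the whole nef cone.
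\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Manin's conjecture predicts how many rational points of bounded height lie on a Fano variety (\cite{FMT, Peyre}). For a variety defined over $\mathbb F_q$, the points over $\mathbb F_q(t)$ are morphisms from $\PP^1$, and they can be sorted by numerical class. The all height form of the conjecture, due to Bourqui and Peyre, asks for an asymptotic formula one class at a time (see \cite{Peyre21} and \cite[Section 1.1]{Tan25}).

Tanimoto \cite{Tan25} proved such a formula for split quintic del Pezzo surfaces, and on part of the nef cone in lower degree, when $q$ is large. His proof rests on the homological sieve of Das, Lehmann, Tanimoto, and Tosteson \cite{DLTT25}, which involves bar complexes, \'etale cohomology, and bounds for Betti numbers. In this paper we obtain these formulas by a direct count, with no condition on $q$.

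\subsection{Main results}

Let $S$ be a smooth split del Pezzo surface of degree $e \leq 7$ over $k = \mathbb F_q$, and put $r = 8-e$. For $\alpha \in N_1(S)_{\mathbb Z}$ we write $M_\alpha = \mathrm{Mor}(\PP^1, S, \alpha)$ and $h(\alpha) = -K_S.\alpha$. The Tamagawa number of $S$ is
\begin{equation}
\label{eq:tau}
\tau_{-K_S}(S) = \frac{q^2}{(1-q^{-1})^{r+2}}\prod_{c} (1-q^{-|c|})^{r+2}\bigl(1 + (r+2)q^{-|c|} + q^{-2|c|}\bigr),
\end{equation}
where $c$ runs over the closed points of $\PP^1$ and $|c|$ is the degree of $c$.

By a \emph{cone} we mean a finite union $\cC \subset \Nef_1(S)$ of rational polyhedral cones, with non-empty interior. We set
\begin{align*}
N(\cC, d) &= \sum_{\alpha \in \cC_{\mathbb Z},\ h(\alpha) \leq d} \#M_\alpha(k),\\
\alpha(-K_S, \cC) &= (r+2)\operatorname{vol}\{\beta \in \cC \mid h(\beta) \leq 1\},
\end{align*}
where the volume is normalized so that $N_1(S)_{\mathbb Z}$ has covolume $1$.

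\subsubsection*{Quintic del Pezzo surfaces}

The first two theorems contain \cite[Theorems 1.1 and 1.3]{Tan25}.

\begin{theo}
\label{theo:I}
Let $S$ be a smooth split quintic del Pezzo surface over any finite field $k = \mathbb F_q$. Let $\ell(\alpha)$ be the minimum of $L.\alpha$ over the ten lines $L \subset S$. For every $\epsilon > 0$ and every ample integral class $\alpha$,
\[
\frac{\#M_\alpha(k)}{q^{h(\alpha)}} = \tau_{-K_S}(S) + O_{q, \epsilon}\bigl(q^{\epsilon h(\alpha) - \ell(\alpha)/2}\bigr).
\]
In particular,
\[
\lim_{m \to \infty} \frac{\#M_{m\alpha}(k)}{q^{-mK_S.\alpha}} = \tau_{-K_S}(S).
\]
\end{theo}

\begin{theo}
\label{theo:II}
Let $S$ be as in Theorem~\ref{theo:I}. For every cone $\cC$, including $\Nef_1(S)$ itself, we have
\[
N(\cC, d) \sim (1-q^{-1})^{-1}\alpha(-K_S, \cC)\,\tau_{-K_S}(S)\,q^d d^4 \qquad (d \to \infty).
\]
\end{theo}

\subsubsection*{Low degree del Pezzo surfaces}

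The same argument gives the next theorem, which contains \cite[Theorem 1.5]{Tan25} and \cite[Theorem 1.2]{DLTT25}.

\begin{theo}
\label{theo:III}
Let $S$ be a smooth split del Pezzo surface of degree $e \leq 4$ over any finite field $\mathbb F_q$. There is a cone $\cC_S$, defined in \eqref{eq:CS}, such that for every cone $\cC \subset \cC_S$ we have
\[
N(\cC, d) \sim (1-q^{-1})^{-1}\alpha(-K_S, \cC)\,\tau_{-K_S}(S)\,q^d d^{9-e} \qquad (d \to \infty).
\]
If $e = 4$, then $\cC_S = \Nef_1(S)$.
\end{theo}

\begin{rema}
The factor $(1-q^{-1})^{-1}$ comes from summing $q^n$ over $n \leq d$, and it appears in \cite[Theorem 1.2]{DLTT25}. It is not displayed in \cite[Theorems 1.3 and 1.5]{Tan25}, where it has to be read as part of the alpha constant.
\end{rema}

All three theorems follow from Theorem~\ref{theo:main}, an estimate for the blow-up of $\PP^1 \times \PP^1$ at any number of points, which contains \cite[Theorem 6.6]{Tan25}. We do not discuss the separate result of \cite{Tan25} on the rationality of $M_\alpha$.

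\subsection{History}

Over number fields, Manin's conjecture for split quintic del Pezzo surfaces is due to de la Bret\`eche \cite{Bre02} for $\mathbb Q$ and to Bernert--Derenthal \cite{BD24} in general. Conic fibrations were used to count points on quartic del Pezzo surfaces in \cite{BB11, BS19}. Over function fields, split quartic surfaces were treated in \cite{DLTT25}, for large $q$ and on a truncated nef cone; see \cite{Tan26} for later developments. We have not found the case of the whole nef cone in degree $4$ in the literature.

The closest work to ours is that of Bernert, Faisant, and Glas \cite{BFG26}, who were the first to remove the condition on $q$ in degree $5$. Their result is stronger than Theorem~\ref{theo:I}: it allows any base curve, its error term has no factor $q^{\epsilon h(\alpha)}$, and it has a motivic version. They divide the nef cone into $120$ subcones and lift the problem to the universal torsor. There they count ten sections subject to the Pl\"ucker equations and to coprimality conditions, by showing that certain vector bundles are balanced on average.

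We also use bundles that are balanced on average, but we have no torsor equations to solve. A curve on $S$ is a pair of maps $\PP^1 \to \PP^1$. Once we fix the divisors along which it meets the exceptional curves, the ordinary M\"obius function separates the two maps, and each becomes a section of a bundle of rank two. Such a bundle has only one invariant besides its degree, and the required average takes a few lines (Lemma~\ref{lemm:average}). Nothing in this count depends on the number of exceptional curves.

Several ingredients are borrowed. The passage to $\PP^1 \times \PP^1$, the inequalities imposed on the class, the upper bound in Corollary~\ref{coro:upper}, and the use of a generating function for the main term come from \cite{DLTT25, Tan25}, which build on \cite{DT24}. Lemma~\ref{lemm:upper} is the analogue of a familiar bound for primitive points of a plane lattice (\cite{HB84}). Averaging over lattices by first fixing a shortest vector and then applying the divisor bound is the device behind Daniel's level of distribution for binary forms (\cite{Dan99}). We prove all of these in the form needed here.

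\section{Del Pezzo surfaces}

\subsection{Notation}

Let $k = \mathbb F_q$ and $B = \PP^1_k$, and let $\Div$ be the set of effective divisors on $B$. For $D \in \Div$ we write $|D|$ for its degree and $\sigma(D)$ for the number of effective divisors $D' \leq D$. The greatest common divisor of $D$ and $D'$ is $D \wedge D'$. The M\"obius function $\mu(D)$ is $(-1)^s$ if $D$ is a sum of $s$ distinct closed points, and $0$ otherwise. Thus $\sum_{D' \leq D}\mu(D')$ is $1$ if $D = 0$ and $0$ otherwise. There are $(q^{n+1}-1)/(q-1) \leq 2q^n$ effective divisors of degree $n$, and
\[
\zeta(t) = \sum_{D} t^{|D|} = \prod_c (1-t^{|c|})^{-1} = \frac{1}{(1-t)(1-qt)}.
\]

Implied constants may depend on $q$, $r$, and $\epsilon$. An estimate containing $\epsilon$ is asserted for every $\epsilon > 0$, so we rename multiples of $\epsilon$ freely. We use the divisor bound
\[
\sigma(D) \ll q^{\epsilon|D|}.
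\]
It holds because $(n+1)q^{-\epsilon n|c|}$ is bounded in $n$ for each $c$, and is at most $1$ as soon as $q^{\epsilon|c|} \geq 2$. We also use the theorem that every vector bundle on the projective line over a field is a direct sum of line bundles (\cite{HM82}).

For $v = (v_1, \dots, v_r) \in \Div^r$ we put $\bar v = \sum v_i$, $|v| = |\bar v|$, and $\mu(v) = \prod \mu(v_i)$. We call $v$ \emph{disjoint} if the $v_i$ have pairwise disjoint supports. For $\bk = (k_1, \dots, k_r) \in \mathbb Z_{\geq 0}^r$ we put $|\bk| = \sum k_i$, and we let $\Div_{\bk}$ be the set of $w \in \Div^r$ with $|w_i| = k_i$ for all $i$. It has $O(q^{|\bk|})$ elements.

\subsection{Contractions to a quadric}
\label{subsec:contractions}

Let $\phi : S \to \PP^1 \times \PP^1$ be the blow-up of $r \geq 1$ rational points $(p_i, p_i')$, where the $p_i$ are distinct and the $p_i'$ are distinct. Let $F, F'$ be the fiber classes of the two projections and let $E_1, \dots, E_r$ be the exceptional curves. These classes form a basis of $\mathrm{Pic}(S)$. To a class $\alpha$ we attach the numbers
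\[
a = F.\alpha, \quad a' = F'.\alpha, \quad k_i = E_i.\alpha, \quad h = -K_S.\alpha = 2a + 2a' - |\bk|,
\]
and
\[
\ell_\phi(\alpha) = \min_{1 \leq i \leq r}\min\{2a - |\bk|,\ 2a' - |\bk|,\ k_i,\ a - k_i,\ a' - k_i\}.
\]
If $\ell_\phi(\alpha) \geq 0$, then $2a$, $2a'$, $|\bk|$, and $\ell_\phi(\alpha)$ all lie between $0$ and $h$.

A split del Pezzo surface of degree $8-r \leq 7$ is a blow-up of $\PP^1 \times \PP^1$ at $r$ rational points. No two of the points lie on a fiber, since there is no curve of self-intersection $\leq -2$. So such a surface has the form above. Up to automorphisms of the target there are finitely many choices of $\phi$, and we set
\begin{equation}
\label{eq:CS}
\cC_S = \bigcup_\phi\, \{\alpha \in \Nef_1(S) \mid \ell_\phi(\alpha) \geq 0\}.
\end{equation}
The following is a variant of \cite[Lemma 2.1]{Tan25} and \cite[Section 3]{DLTT25}.

\begin{lemm}
\label{lemm:contraction}
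Let $S$ be a split del Pezzo surface of degree $4$ or $5$, and let $\alpha$ be a nef class. Then $\ell_\phi(\alpha) \geq 0$ for some $\phi$. In degree $5$ we have $\ell_\phi(\alpha) \geq \ell(\alpha)$ for some $\phi$.
\end{lemm}

\begin{proof}
Choose $\phi$ so that $|\bk|$ is minimal, and let $i \neq j$. The lines $F - E_i$, $F - E_j$, and $E_l$ for $l \neq i, j$ are pairwise disjoint. Contracting them gives a split del Pezzo surface of degree $8$ whose Picard lattice is spanned by $F$ and $F + F' - E_i - E_j$. This lattice is even, so the surface is $\PP^1 \times \PP^1$. By minimality $(a - k_i) + (a - k_j) \geq k_i + k_j$, that is, $a \geq k_i + k_j$.

Hence $2a - |\bk| \geq 0$ if $r = 4$, and $2a - |\bk| \geq a - k_3$ if $r = 3$. The same holds for $a'$. Since $k_i$, $a - k_i$, and $a' - k_i$ are intersection numbers of $\alpha$ with lines, both claims follow.
\end{proof}

\section{Our set up}

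In this section and the next, $\phi : S \to \PP^1 \times \PP^1$ is any blow-up as in Section~\ref{subsec:contractions}, not necessarily del Pezzo. We fix a non-zero integral class $\alpha$ with $\ell_\phi(\alpha) \geq 0$.

\subsection{M\"obius inversion}

For $v \in \Div^r$, let $R(v)$ be the number of $k$-morphisms $f : B \to \PP^1$ of degree $a$ such that $v_i$ is a subscheme of $f^{-1}(p_i)$ for every $i$. It is zero unless $v$ is disjoint. We define $R'(v)$ in the same way from $a'$ and the $p_i'$. Everything proved below for $R$ also applies to $R'$.

Our assumptions give $(a, a') \neq (0, 0)$. A pair $(f, f')$ of degrees $(a, a')$ is therefore a non-constant map to $\PP^1 \times \PP^1$, and it lifts uniquely to $S$. The lift pulls $E_i$ back to the divisor $g_i = f^{-1}(p_i) \cap f'^{-1}(p_i')$. Thus $M_\alpha(k)$ is the set of pairs for which $g = (g_i)$ lies in $\Div_{\bk}$. For $w \in \Div^r$, the sum of $\mu(u)$ over all $u \in \Div^r$ with $w + u \leq g$ is $1$ if $w = g$ and $0$ otherwise. Hence
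\begin{equation}
\label{eq:mobius}
\#M_\alpha(k) = \sum_{w \in \Div_{\bk}}\ \sum_{u \in \Div^r} \mu(u)\,R(w+u)\,R'(w+u).
\end{equation}

\subsection{The space of sections}

Let $\lambda_i$ be a linear form on $k^2$ whose kernel is the line $p_i$. For disjoint $v$ we define
\[
\cE_v = \ker\Bigl(\cO_B^{\oplus 2} \xrightarrow{\ (\lambda_i)\ } \bigoplus_{i=1}^r \cO_{v_i}\Bigr).
\]
The map is surjective, so $\cE_v$ is a bundle of rank two and degree $-|v|$. The sections of $\cE_v(n)$ are the pairs $s$ of binary forms of degree $n$ such that $\lambda_i(s)$ vanishes on $v_i$ for all $i$. We call $s$ \emph{primitive} if its two forms have no common zero. Then $(q-1)R(v)$ is the number of primitive sections of $\cE_v(a)$.

Let $b(v)$ be the least $n$ such that $\cE_v(n)$ has a non-zero section. The splitting theorem gives
\begin{equation}
\label{eq:split}
\cE_v \cong \cO(-b(v)) \oplus \cO(b(v) - |v|), \qquad 0 \leq b(v) \leq |v|/2.
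\end{equation}
We write $b'(v)$ for the corresponding number defined by the $p_i'$.

\section{Main results}

\subsection{Upper bounds}

\begin{lemm}
\label{lemm:upper}
For every $v \in \Div^r$ we have $R(v) \ll 1 + q^{2a - |v|}$.
\end{lemm}

\begin{proof}
If $R(v) \neq 0$, then $v$ is disjoint and $\cE_v(a)$ has a nowhere vanishing section. This gives an exact sequence
\[
0 \to \cO \to \cE_v(a) \to \cO(2a - |v|) \to 0,
\]
so $h^0(\cE_v(a)) \leq 1 + \max\{0, 2a - |v| + 1\}$.
\end{proof}

\begin{coro}
\label{coro:upper}
We have $\#M_\alpha(k) \ll q^h$.
\end{coro}

\begin{proof}
Since $2a, 2a' \geq |\bk|$, Lemma~\ref{lemm:upper} gives
\[
\#M_\alpha(k) \leq \sum_{w \in \Div_{\bk}} R(w)R'(w) \ll q^{|\bk|}q^{2a - |\bk|}q^{2a' - |\bk|} = q^h. \qedhere
\]
\end{proof}

\subsection{Counting curves through rank two bundles}

We put
\[
\kappa = \frac{q}{1-q^{-1}}\prod_c (1 - q^{-2|c|}), \qquad
\varrho(v) = q^{-|v|}\prod_{c \leq \bar v}(1 + q^{-|c|})^{-1}
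\]
for disjoint $v$, and $\varrho(v) = 0$ for all other $v$. The first lemma evaluates $R(v)$ with an error controlled by $b(v)$. The second bounds this error on average.

\begin{lemm}
\label{lemm:count}
For disjoint $v$ we have
\[
R(v) = \kappa q^{2a}\varrho(v) + O\bigl((a+1)\,\sigma(\bar v)\,q^{a - b(v)}\bigr).
\]
\end{lemm}

\begin{proof}
For every integer $n$, the number of non-zero sections of $\cE_v(n)$ is
\begin{equation}
\label{eq:sections}
q^{2n + 2 - |v|} + O(q^{n - b(v)}).
\end{equation}
To see this, twist \eqref{eq:split} by $\cO(n)$. If both summands have degree $\geq -1$, the number is $q^{2n+2-|v|} - 1$, and $1 \leq q^{n - b(v) + 1}$. Otherwise the number and $q^{2n+2-|v|}$ both lie between $0$ and $q^{n - b(v) + 1}$.

Let $D \in \Div$, and put $j(D) = |D \wedge \bar v|$ and $v^D = (v_i - v_i \wedge D)_i$. Dividing by an equation of $D$ identifies the sections of $\cE_v(a)$ whose two forms vanish on $D$ with the sections of $\cE_{v^D}(a - |D|)$. We have $|v^D| = |v| - j(D)$, and multiplying by an equation of $D \wedge \bar v$ shows that $b(v) \leq b(v^D) + j(D)$. A non-zero pair of forms of degree $a$ can vanish on $D$ only if $|D| \leq a$. So M\"obius inversion and \eqref{eq:sections} give
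\[
(q-1)R(v) = \sum_{|D| \leq a} \mu(D)\,q^{j(D)}\Bigl(q^{2a + 2 - |v| - 2|D|} + O\bigl(q^{a - b(v) - |D|}\bigr)\Bigr).
\]
Sorting $D$ by the value of $D \wedge \bar v$, we find
\[
\sum_{|D| = n} q^{j(D)} \leq \sum_{D' \leq \bar v} q^{|D'|}\cdot 2q^{n - |D'|} = 2\sigma(\bar v)q^n.
\]
Hence the error terms add up to $O((a+1)\sigma(\bar v)q^{a - b(v)})$. By the same bound, extending the main term to all $D$ costs $O(\sigma(\bar v)q^{a - |v|})$, which is acceptable because $b(v) \leq |v|$. Finally,
\[
\sum_D \mu(D)q^{j(D) - 2|D|} = \prod_{c \leq \bar v}(1 - q^{-|c|})\prod_{c \not\leq \bar v}(1 - q^{-2|c|}),
\]
and multiplying this by $q^{2a+2-|v|}/(q-1)$ gives $\kappa q^{2a}\varrho(v)$.
\end{proof}

\begin{lemm}
\label{lemm:average}
We have
\[
\sum_{w \in \Div_{\bk} \text{ disjoint}} q^{-b(w)} \ll q^{(1/2 + \epsilon)|\bk|} + \sum_{i=1}^r q^{k_i} \ll q^{a + \epsilon h - \ell_\phi(\alpha)/2}.
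\]
\end{lemm}

\begin{proof}
For each $w$ choose a non-zero section $s$ of $\cE_w(b(w))$.

First consider those $w$ for which no $\lambda_i(s)$ is the zero form. For each $b \leq |\bk|/2$ there are at most $q^{2b+2}$ pairs $s$ of degree $b$. Each pair comes from $O(q^{\epsilon|\bk|})$ tuples $w$ by the divisor bound, since $w_i \leq \operatorname{div}\lambda_i(s)$. These $w$ therefore contribute
\[
\ll q^{\epsilon|\bk|}\sum_{0 \leq b \leq |\bk|/2} q^{2b}q^{-b} \ll q^{(1/2+\epsilon)|\bk|}.
\]

Now suppose that $\lambda_i(s) = 0$. Then $s$ is a single non-zero form times a vector spanning the line $p_i$. For $j \neq i$ this vector is not killed by $\lambda_j$, so the form vanishes on $w_j$. Thus $b(w) \geq |\bk| - k_i$. There are $O(q^{|\bk|})$ tuples in all, so these contribute $O(q^{k_i})$.

This proves the first bound. The second follows from the definition of $\ell_\phi$.
\end{proof}

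We can now replace $R$ and $R'$ in \eqref{eq:mobius} by their main terms. Define the absolutely convergent sum
\[
A(\bk) = q^{|\bk|}\sum_{w \in \Div_{\bk}}\ \sum_{u \in \Div^r}\mu(u)\,\varrho(w+u)^2.
\]

\begin{prop}
\label{prop:replace}
If $\ell_\phi(\alpha) > 0$, then
\[
q^{-h}\,\#M_\alpha(k) = \kappa^2A(\bk) + O\bigl(q^{\epsilon h - \ell_\phi(\alpha)/2}\bigr).
\]
\end{prop}

\begin{proof}
Write $\ell = \ell_\phi(\alpha)$ and $v = w + u$, and put $P(v) = \kappa q^{2a}\varrho(v)$ and $P'(v) = \kappa q^{2a'}\varrho(v)$. By \eqref{eq:mobius} it is enough to show that
\[
\sum_{w \in \Div_{\bk}}\ \sum_{u \in \Div^r} |R(v)R'(v) - P(v)P'(v)| \ll q^{h + \epsilon h - \ell/2}.
\]

\emph{The terms with $|u| > \ell$.} As $2a' - |\bk| - \ell \geq 0$, Lemma~\ref{lemm:upper} gives $R'(v) \ll q^{2a' - |\bk| - \ell}$. As $a > 0$, each map $f$ of degree $a$ is non-constant, and it is counted by $R(w+u)$ for at most $\prod_i \sigma(f^*p_i)^2 \ll q^{\epsilon h}$ pairs $(w, u)$. There are $O(q^{2a})$ such maps. Therefore
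\[
\sum_w\sum_{|u| > \ell} R(v)R'(v) \ll q^{2a + \epsilon h}q^{2a' - |\bk| - \ell} = q^{h + \epsilon h - \ell}.
\]
Since $\varrho(v) \leq q^{-|v|}$, we also have
\[
\sum_w\sum_{|u| > \ell} P(v)P'(v) \ll q^h\sum_{|u| > \ell}q^{-2|u|} \leq q^{h - \ell/2}\,\zeta(q^{-3/2})^r.
\]

\emph{The terms with $|u| \leq \ell$.} Only disjoint $v$ contribute. Here $|v| \leq \min\{2a, 2a'\} \leq h$, so $R'(v) \ll q^{2a' - |v|}$ by Lemma~\ref{lemm:upper}. Also $P(v) \ll q^{2a - |v|}$. From $\cE_v \subset \cE_w$ we get $b(v) \geq b(w)$, and likewise $b'(v) \geq b'(w)$. Lemma~\ref{lemm:count} and the divisor bound now give
\begin{align*}
|R(v)R'(v) - P(v)P'(v)| &\leq |R(v) - P(v)|\,R'(v) + P(v)\,|R'(v) - P'(v)|\\
&\ll q^{h + \epsilon h - |u|}\bigl(q^{-a - b(w)} + q^{-a' - b'(w)}\bigr).
\end{align*}
By Lemma~\ref{lemm:average}, the sum of the last factor over all disjoint $w$ is $O(q^{\epsilon h - \ell/2})$. It remains to note that $\sum_{|u| \leq \ell}q^{-|u|} \leq (2\ell + 2)^r \ll q^{\epsilon h}$.
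\end{proof}

\subsection{Virtual curve counting}

For any $r \geq 1$ we define $\tau_{-K_S}(S)$ by \eqref{eq:tau}.

\begin{prop}
\label{prop:euler}
We have $\kappa^2A(\bk) = \tau_{-K_S}(S) + O\bigl(q^{-(1/2 - \epsilon)\min_i k_i}\bigr)$.
\end{prop}

\begin{proof}
Consider $\mathsf Z(\mathbf t) = \sum_{\bk}A(\bk)t_1^{k_1}\cdots t_r^{k_r}$. As a sum over $(w, u)$ it converges absolutely for $|t_i| < 1$, and it factors over the closed points of $B$. Fix $c$, and put $x = q^{-|c|}$ and $y_i = (t_i/q)^{|c|}$. In a non-zero term, $c$ occurs in $w_i + u_i$ for at most one $i$. If it occurs there with multiplicity $n \geq 1$, then its multiplicities in $(w_i, u_i)$ are $(n, 0)$ or $(n-1, 1)$. So the factor at $c$ is
\[
\mathsf Z_c = 1 + \sum_{i=1}^r\sum_{n \geq 1}\frac{y_i^n - x^2y_i^{n-1}}{(1+x)^2} = 1 + \sum_{i=1}^r\frac{y_i - x^2}{(1+x)^2(1 - y_i)}.
\]
Let $0 < \theta < 1/2$. If $|t_i| \leq q^\theta$ for all $i$, then $|y_i| \leq x^{1-\theta}$, so $\mathsf Z_c = 1 + \sum_i y_i + O(x^{2 - 2\theta})$ and
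\[
\mathsf Z_c\prod_{i}(1 - y_i) = 1 + O(x^{2 - 2\theta}).
\]
Since $2 - 2\theta > 1$, the formula for $\zeta(t_i/q)$ shows that
\[
H(\mathbf t) := \mathsf Z(\mathbf t)\prod_i(1 - t_i) = \prod_i(1 - t_i/q)^{-1}\prod_c\Bigl(\mathsf Z_c\prod_i(1 - y_i)\Bigr)
\]
extends holomorphically to the polydisc $|t_i| < q^{1/2}$. Its Taylor coefficients $H_{\mathbf j}$ therefore satisfy $\sum_{\mathbf j}|H_{\mathbf j}|q^{\theta|\mathbf j|} < \infty$, and
\[
A(\bk) = \sum_{\mathbf j \leq \bk}H_{\mathbf j} = H(1, \dots, 1) + O_\theta\bigl(q^{-\theta\min_i k_i}\bigr).
\]
At $\mathbf t = (1, \dots, 1)$ we have $y_i = x$ and $\mathsf Z_c = 1 + rx/(1+x)^2$. Hence
\[
\kappa^2H(1, \dots, 1) = \frac{q^2}{(1-q^{-1})^{r+2}}\prod_c(1 - x^2)^2(1 - x)^r\,\frac{1 + (r+2)x + x^2}{(1+x)^2},
\]
which is \eqref{eq:tau}.
\end{proof}

\subsection{The main result}

\begin{theo}
\label{theo:main}
Let $k = \mathbb F_q$ be any finite field. Let $\phi : S \to \PP^1 \times \PP^1$ be the blow-up of $r \geq 1$ rational points, no two of which lie on a fiber of either projection. For every $\epsilon > 0$ and every integral class $\alpha$ with $\ell_\phi(\alpha) > 0$,
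\[
\frac{\#M_\alpha(k)}{q^{h(\alpha)}} = \tau_{-K_S}(S) + O_{q, r, \epsilon}\bigl(q^{\epsilon h(\alpha) - \ell_\phi(\alpha)/2}\bigr).
\]
In particular, $\#M_{m\alpha}(k)/q^{mh(\alpha)} \to \tau_{-K_S}(S)$ as $m \to \infty$.
\end{theo}

\begin{proof}
The estimate follows from Propositions~\ref{prop:replace} and~\ref{prop:euler}, because $\ell_\phi(\alpha) \leq \min_i k_i \leq h$. For the limit, apply it to $m\alpha$ with $\epsilon = \ell_\phi(\alpha)/(4h(\alpha))$.
\end{proof}

An ample class is positive on the curves $E_i$, $F - E_i$, and $F' - E_i$. So the theorem applies to every ample class with $2a > |\bk|$ and $2a' > |\bk|$, which is the setting of \cite[Theorem 6.6]{Tan25}.

\section{Applications}

We first sum Theorem~\ref{theo:main} over a cone.

\begin{prop}
\label{prop:cone}
Let $S$ be a smooth split del Pezzo surface of degree $8 - r \leq 7$ over $\mathbb F_q$, and let $\cC \subset \cC_S$ be a cone. Then
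\[
N(\cC, d) \sim (1-q^{-1})^{-1}\alpha(-K_S, \cC)\,\tau_{-K_S}(S)\,q^dd^{r+1} \qquad (d \to \infty).
\]
\end{prop}

\begin{proof}
Let $\cC_n$ be the set of integral classes in $\cC$ with $h(\alpha) = n$. The slice $\cC \cap \{h = 1\}$ is a finite union of polytopes in an affine space of dimension $r+1$, and $h$ maps $N_1(S)_{\mathbb Z}$ onto $\mathbb Z$ because $h(E_1) = 1$. Counting lattice points in the dilates of this slice gives
\[
\#\cC_n = \alpha(-K_S, \cC)n^{r+1} + O(n^r).
\]

Fix $0 < \eta < 1$ and let $\alpha \in \cC_n$. If $\ell_\phi(\alpha) > \eta n$ for some $\phi$, then Theorem~\ref{theo:main} with $\epsilon = \eta/4$ gives
\[
q^{-n}\#M_\alpha(k) = \tau_{-K_S}(S) + O_\eta(q^{-\eta n/4}).
\]
Otherwise $0 \leq \ell_\phi(\alpha) \leq \eta n$ for some $\phi$. Then one of the finitely many linear forms defining the functions $\ell_\phi$ takes a value in $[0, \eta n]$ at $\alpha$. None of these forms is proportional to $h$, since each omits $a$ or $a'$. So there are $O(\eta n^{r+1} + n^r)$ such classes, with a constant independent of $\eta$, and each has $\#M_\alpha(k) \ll q^n$ by Corollary~\ref{coro:upper}.

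Letting $n \to \infty$ and then $\eta \to 0$, we obtain
\[
\sum_{\alpha \in \cC_n}\#M_\alpha(k) \sim \alpha(-K_S, \cC)\,\tau_{-K_S}(S)\,q^nn^{r+1}.
\]
The proposition follows, as $\sum_{n \leq d}q^nn^{r+1} \sim (1-q^{-1})^{-1}q^dd^{r+1}$.
\end{proof}

\subsection{Split quintic del Pezzo surfaces}

\begin{proof}[Proof of Theorem~\ref{theo:I}]
Let $\alpha$ be ample. Lemma~\ref{lemm:contraction} provides $\phi$ with $\ell_\phi(\alpha) \geq \ell(\alpha) > 0$. Now apply Theorem~\ref{theo:main} with $r = 3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:II}]
By Lemma~\ref{lemm:contraction} we have $\cC_S = \Nef_1(S)$, so Proposition~\ref{prop:cone} applies to every cone.
\end{proof}

\subsection{Low degree del Pezzo surfaces}

\begin{proof}[Proof of Theorem~\ref{theo:III}]
Fix any $\phi$. The ample class $-K_S + 2F + 2F'$ has $a = a' = 4$ and $k_i = 1$. Since $r \leq 7$, the function $\ell_\phi$ is positive at this class, so $\cC_S$ has non-empty interior. If $e = 4$, then $\cC_S = \Nef_1(S)$ by Lemma~\ref{lemm:contraction}. The asymptotic formula is Proposition~\ref{prop:cone}, with $r + 1 = 9 - e$.
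\end{proof}

\end{document}
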